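\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{Diffusion in the nearly circular stadium billiard}
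\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stadium billiard whose straight segments have a small length
$\ell$. We prove that, on the scale of $\ell^{-5/2}$ collisions, the angle of
reflection converges to the latitude of a Brownian motion on the sphere, for
every absolutely continuous initial distribution. This establishes the
$\ell^{5/2}$ diffusion law found numerically by Borgonovi, Casati and Li, and
the diffusion equation proposed by Lozej and Robnik. The proof combines
Aubry--Mather theory, a Poincar\'e inequality derived from the Hopf argument,
and equidistribution in the space of lattices.
\end{abstract}

\section*{Introduction}

The stadium is bounded by two unit semicircles and two parallel segments of
length $\ell$. For $\ell=0$ it is a disc, and the angle of reflection is
conserved. For every $\ell>0$ the billiard is hyperbolic and ergodic
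\cite{Bun79}. Much is known about its statistics at fixed $\ell$. Correlations
decay like $1/n$ \cite{Mar04,CZ08,BMT21}. B\'alint and Gou\"ezel \cite{BG06}
proved that Birkhoff sums typically have Gaussian fluctuations of size
$\sqrt{n\log n}$; see \cite{LMM25} for the functional version. These results
rest on a Young tower built for one table at a time, and their leading terms
come from the rare orbits that bounce between the segments. They do not say how
long a typical orbit takes to forget its initial angle, or how it does so. We
answer these questions at the transition from the disc to the stadium.

The answer was predicted by physicists. A collision changes the angle by
$O(\ell)$, so independent changes would give a diffusion coefficient of order
$\ell^2$. Borgonovi, Casati and Li \cite{BCL96} observed the order $\ell^{5/2}$
instead, and this law underlies the theory of quantum localization in the
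stadium \cite{BCL96,CP99}. The exponent had appeared for the sawtooth map in
work of Dana, Murray and Percival \cite{DMP89}. It is attributed to partial
barriers to transport, in the sense of MacKay, Meiss and Percival \cite{MMP84}.
Lozej and Robnik \cite{LR18} found that the whole relaxation is described by a
diffusion equation of Legendre type. To our knowledge, neither an upper nor a
lower bound of the predicted order had been proved. Theorem~\ref{main} gives
both, together with the limit process.

The question is an instance of Chirikov's prediction \cite{Chi79} that the
actions of a chaotic, nearly integrable Hamiltonian system perform a diffusion.
Rigorous results of this kind, such as \cite{CG23,GKMR26}, concern measures
carried by hyperbolic laminations of zero volume. Here the unperturbed system
is integrable and the initial condition is typical for the Liouville measure.
Of course, the perturbation is not smooth, and this is why no invariant curve
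survives.

The main difficulty is that the hyperbolicity disappears as $\ell\to0$, and
that no rescaling makes the geometry uniform: resonances of all sizes remain,
and every orbit has to cross them. We do not construct a tower or estimate a
rate of mixing. We treat the problem as one of homogenization instead. First,
Birkhoff periodic orbits serve as barriers and provide a family of boxes with
bounded geometry, running through the whole phase space. Second, in these boxes
we bound the oscillation of a resolvent by its martingale energy. Third, we
derive Ohm's law for the flux through the barriers. The local resistance is a
function of a planar lattice, and equidistribution of these lattices makes the
mean resistance independent of the angle.

Several tools are borrowed. Standard pairs and growth lemmas are as in
\cite{CM06,CD09}. The separation of singularities into low and high orders
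comes from Sinai and Chernov \cite{SC87}, and the energy method for resolvents
from Kipnis and Varadhan \cite{KV86}. The exponential profile of the gaps in
Section~\ref{ss:limit} is the scaling limit of Percival's explicit cantori of
the sawtooth map \cite{Per80}.

Section~\ref{s:results} states the results. Section~\ref{s:back} gives
hyperbolicity estimates that are uniform in $\ell$. Sections~\ref{s:barriers}
and~\ref{s:poincare} carry out the first two steps above, and
Section~\ref{s:proof} proves Ohm's law and the main theorem.

\section{Results}\label{s:results}

Let $T$ be the billiard map of the stadium. We describe a collision by its
normalized arclength $r\in\R/\Z$ and by $p=\sin\theta\in(-1,1)$, where $\theta$
is the angle with the normal. The phase space and the invariant measure
$\dd\mu=\frac12\dd r\dd p$ then do not depend on $\ell$. Write
$p_n=p\circ T^n$.

\begin{thm}\label{main}
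There is a constant $D\in(0,\infty)$ with the following property. Let the
initial point have a fixed distribution, absolutely continuous with respect to
$\mu$. As $\ell\to0$, the process
$\bigl(p_{\lfloor t\ell^{-5/2}\rfloor}\bigr)_{t\geq0}$ converges in
distribution, in the Skorokhod topology, to the diffusion with generator
\[
 \cL=D\,\frac{\rm d}{{\rm d}p}\Bigl((1-p^2)\frac{\rm d}{{\rm d}p}\Bigr),
\]
started from the law of $p_0$.
\end{thm}

The limit is the height of a Brownian motion on the unit sphere, so that
$\theta$ becomes its latitude. The constant is $D=8/(\sqrt\pi\,\Omega)$, where
$\Omega$ is the resistivity \eqref{Omega} of an explicit piecewise linear
system driven by a random lattice. We have no closed formula for it. The
exponent arises because $p$ makes an effective step of size $\ell$ only once in
every $\ell^{-1/2}$ collisions.

\begin{cor}
Let $f,g\in L^2([-1,1],\frac12\dd p)$ have coefficients $f_k,g_k$ in the
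orthonormal basis of Legendre polynomials. For
$n=\lfloor t\ell^{-5/2}\rfloor$ and $\ell\to0$,
\[
 \int f(p_0)g(p_n)\dd\mu\to\sum_{k\geq0}e^{-Dk(k+1)t}f_kg_k,
 \qquad
 \int(p_n-p_0)^2\dd\mu\to\frac23\bigl(1-e^{-2Dt}\bigr).
\]
\end{cor}
\begin{proof}
The Legendre polynomials satisfy $\cL P_k=-Dk(k+1)P_k$. This gives the result
for polynomials. The general case follows by density, as $\mu$ is invariant.
\end{proof}

\begin{cor}
Run the billiard flow at unit speed from a collision distributed as in
Theorem~\ref{main}, and let $p(t)$ be the value of $p$ at the last collision up
to time $t$. Then $p(t\ell^{-5/2})$ converges to the diffusion with generator
$\cL/(2\sqrt{1-p^2})$.
\end{cor}
\begin{proof}
The free path converges uniformly to $2\sqrt{1-p^2}$. The rescaled clock thus
converges, jointly with the process, to a continuous strictly increasing
function, and we may change time.
\end{proof}

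Throughout, $c$ and $C$ are positive constants independent of $\ell$, which may
change from line to line, and $\ell$ is small. We write $f\asymp g$ if
$c\leq f/g\leq C$. Integer parts are omitted.

\section{Background material on the stadium billiard}\label{s:back}

\subsection{Equations of motion}

Write the $n$-th collision point as $(\gamma_n+\sin\phi_n,-\cos\phi_n)$, where
$\phi_n$ is the direction of the tangent. On the arcs,
$\gamma_n=\frac\ell2\sgn\sin\phi_n$. On the segments, $\phi_n\in\pi\Z$ and
$|\gamma_n|\leq\ell/2$; such a collision is called \emph{flat}. Let
$\psi_n=\theta_n+\pi/2$ be the angle with the tangent, so that
$p_n=-\cos\psi_n$. The outgoing line has direction and angular momentum
\begin{equation}\label{exact}
\begin{aligned}
 \alpha_n&=\phi_n+\psi_n=\phi_{n+1}-\psi_{n+1},\\
 \rho_n&=\cos\psi_n+\gamma_n\sin\alpha_n
       =\cos\psi_{n+1}+\gamma_{n+1}\sin\alpha_n .
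\end{aligned}
\end{equation}
In particular $|p_{n+1}-p_n|\leq\ell$. We identify a phase point with its line
$(\alpha,\rho)$, and divide by the central symmetry, which preserves $p$.
Angles are then defined modulo $\pi$, and we lift them to $\R$ along orbits.

The pairs $(n,i)\in\Z^2$ are called \emph{kinks}. An orbit passes above,
through or below $(n,i)$ according to the sign of $\phi_n-i\pi$. These signs
form its \emph{itinerary}.

Fix a compact interval $J\subset(0,\pi)$. Unless stated otherwise we work where
$\psi\in J$, enlarging $J$ slightly when needed, and constants may depend on
$J$. Put $\chi=\arccos\rho$ and
\[
 N=\sqrt{\frac{\pi}{4\ell}},\qquad X=\frac N\pi(\alpha-\chi),\qquad
 Y=\frac{\chi}{2\ell}.
\]
A \emph{unit} of time is $N$ steps. Distances are measured in $(X,Y)$, and $Y$
is called the \emph{height}. We have $X=N\phi/\pi+O(1/N)$ and
$Y=\psi/2\ell+O(1)$. The distance from an orbit to the kink $(n,i)$ is
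$|X_n-Ni|$. The \emph{clearance} $\cl_n$ is $N$ times the distance from the
$n$-th collision to the endpoints of the segments. Flat collisions have
$\cl_n\leq1/N$. We use the invariant measure
$m=\sin\chi\dd X\dd Y=Z\mu$, where $Z\sim N/\ell\asymp N^3$.

Expanding \eqref{exact} to first order in $\ell$ gives
\begin{equation}\label{XY}
\begin{aligned}
 Y_n-Y_{n-1}&=-(\gamma_n/\ell)\cos\phi_n+O(\ell),\\
 N(X_n-X_{n-1})&=Y_{n-1}+\tfrac14|\sin\phi_n|\cot\psi_n+O(\ell).
\end{aligned}
\end{equation}
For two orbits let $x=X'-X$ and $v=Y'-Y$. Let $j_n$ be the number of kinks
between them at time $n$, with the sign of $\phi_n'-\phi_n$; a kink that is hit
counts fractionally. Then
\begin{equation}\label{rough}
 N(x_n-x_{n-1})=v_{n-1}+O(1),\qquad
 |v_n-v_{n-1}|\leq C(1+|x_n|)/N+C|j_n|.
\end{equation}
While $x$ and $v$ remain bounded, we have more precisely
\begin{equation}\label{fine}
 N(x_n-x_{n-1})=v_{n-1}+o(1),\qquad
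 v_n-v_{n-1}=\frac{\frac\pi2|\sin\phi_n|\,x_n+o(1)}N-j_n.
\end{equation}

\subsection{Hyperbolicity and distortion}

The \emph{slope} of a tangent vector is
$s=\gamma\cos\alpha-{\rm d}\rho/{\rm d}\alpha$. Let
$a_n=(\gamma_{n+1}-\gamma_n)\cos\alpha_n$ and $b_n=2/\sin\psi_{n+1}$. We have
$0\leq a_n\leq\ell$, since $\gamma$ increases with the abscissa of the
collision point. With $\tilde s=s_n+a_n$, differentiating \eqref{exact} gives
\begin{equation}\label{rule}
\begin{array}{lll}
 {\rm d}\alpha_{n+1}=(1+b_n\tilde s)\,{\rm d}\alpha_n,\quad&
 s_{n+1}=\tilde s/(1+b_n\tilde s)\quad&\text{on an arc,}\\[2pt]
 {\rm d}\alpha_{n+1}=-{\rm d}\alpha_n,&
 s_{n+1}=\tilde s+2\sin\psi_{n+1}\quad&\text{on a segment.}
\end{array}
\end{equation}
A \emph{$u$-curve} is a curve with $s>0$. Along it,
$(|{\rm d}\alpha|,s|{\rm d}\alpha|)$ is multiplied by unipotent matrices with
nonnegative entries. Hence its \emph{length} $\int N(1+s)|{\rm d}\alpha|$ never
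decreases. When $s\asymp1/N$, the curve has ${\rm d}Y/{\rm d}X\asymp1$ and this
length is comparable to the usual one. The next collision point moves
monotonically along a $u$-curve. Thus, if the ends of a $u$-curve share a
future itinerary, so do all its points. An \emph{$s$-curve} is the time
reversal of a $u$-curve. We write $\Lambda_n=|{\rm d}\alpha_n/{\rm d}\alpha_0|$.

Fix a small constant $c_0$. An orbit segment is \emph{tame} if it has
$\psi\in J$ and avoids the neighbourhood $\{|p|<c_0/N,\ |\sin\phi|<c_0\}$ of
the bouncing orbits.

\begin{lem}\label{hyp}
There is $\kappa>0$ such that along a tame orbit, for $s_0\geq0$ and $n\geq N$,
\[
 s_n\geq c/N,\qquad \Lambda_n\geq c(1+Ns_0)e^{\kappa n/N}.
\]
Changing $s_0$ changes $Ns_n$ by at most $Ce^{-\kappa n/N}$. If none of the
last $k\leq N$ collisions is flat, then $s_n\leq C/k$.
\end{lem}
\begin{proof}
Summation by parts gives
$\sum a_k=\ell\sum|\sin\phi_k|\sin\psi_k+O(\ell)$. If $|\sin\phi_k|<c_0$, then
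$|p_k|\geq c_0/N$. During the next $c_0N/2$ steps, $\phi$ then moves modulo
$\pi$ by amounts $\theta_j+\theta_{j+1}$ of constant sign and comparable size,
between $c/N$ and $\pi-c$. Hence $\sum a_k\geq c/N$ over any unit of time.

The slope is bounded below by the solution of the first rule in \eqref{rule}
started from $0$ one unit earlier. This solution is at most $N\ell$, so it
satisfies $s_{k+1}\geq(1-C/N)(s_k+a_k)$. Thus $s_n\geq c/N$. On arcs, $1/s$
grows by at least $1$ per step while $s\geq C/N$, which gives the upper bound.

A tame orbit has no two consecutive flat collisions. As $s|{\rm d}\alpha|$ does
not decrease, the first unit expands by $c(1+Ns_0)$. Each later arc expands by
$1+c/N$. Finally $|s_n-s_n'|=|s_0-s_0'|/(\Lambda_n\Lambda_n')$.
\end{proof}

Suppose that two orbits have the same itinerary, without flat collisions. By
\eqref{exact}, their difference $(\Delta\alpha,\Delta p)$ follows the first
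rule in \eqref{rule} exactly, with $s=\Delta p/\Delta\alpha$ and with
$a_n,b_n$ replaced by mean values. By concavity of $|\cos|$, the mean value of
$a_n$ is at least half its value on either orbit. So Lemma~\ref{hyp} applies to
such differences when one of the orbits is tame. A nonzero difference that
stays bounded can never enter the expanding cone. Therefore:
\begin{equation}\label{unique}
\parbox{0.85\textwidth}{Tame orbits without flat collisions that share their
itinerary for $n\geq0$ approach each other exponentially, with $v\asymp-x$. If
they share it for all $n\in\Z$, they coincide.}
\end{equation}

\begin{lem}\label{dist}
Let $z,z'$ be the ends of a $u$-curve or an $s$-curve whose points share their
itinerary on $[1,n]$ and whose images up to time $n$ have length at most $d$.
Attach slopes $s_0,s_0'>0$ to $z,z'$. If the orbits are tame and
$s_0,s_0'\geq c/N$, then
\[
 |\log(\Lambda_n/\Lambda_n')|+|\log(s_n/s_n')|\leq Cd+2|\log(s_0/s_0')|.
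\]
If we only know that $n$, $1/s_0$, $1/s_0'$ and all $1/\sin\psi_k$ are bounded
by a power of $N$, the same holds with $N^Cd$ in place of $Cd$.
\end{lem}
\begin{proof}
By positivity, $\log\Lambda_n$ and $\log s_n$ are $1$-Lipschitz functions of
the logarithm of any earlier slope. Replace the coefficients of one orbit by
those of the other, one step at a time. Step $k$ costs at most
$C|\Delta a_k|/s_k+C|\Delta\psi_{k+1}|/\sin\psi_{k+1}$. Since
$1/s_{k+1}\leq1/s_k+b_k$, this gives the second statement.

In the tame case let $d_k$ be the length of the $k$-th image. The cost is at
most $Cd_k/N$, except at the first step and next to flat collisions, where it
is at most $Cd_k$. We have $\sum d_k\leq CNd$ by Lemma~\ref{hyp}. The sum over
flat collisions is geometric, because a segment followed by an arc multiplies
$|{\rm d}\alpha|$ by at least $3$.
\end{proof}

\section{Barriers and resonances}\label{s:barriers}

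\subsection{Birkhoff orbits}

By \eqref{exact}, orbits without flat collisions are the critical points of
the action
\[
 \sum_n(2+\ell|\sin\phi_n|)\sin\psi_n,\qquad
 \phi_n=\frac{\alpha_n+\alpha_{n-1}}2,\quad
 \psi_n=\frac{\alpha_n-\alpha_{n-1}}2
\]
(the generating function used in \cite{BM22}). Outside a neighbourhood of $J$,
extend $2\sin\psi$ to a uniformly concave function and cut off the term in
$\ell$. Each summand is then semiconvex, with mixed derivative at least $c$.
Aubry--Mather theory \cite{Ban88} gives the following. For each reduced
fraction $\omega=i/q$ there is a sequence with $\alpha_{n+q}=\alpha_n+i\pi$
that maximizes the action of every finite segment with fixed ends. Its
translates $(\alpha_{n+k}+j\pi)_n$ are totally ordered, and two maximizing
sequences cross at most once.

We call these translates the \emph{leaves} of $\omega$. A \emph{gap} is the
region between consecutive leaves, and its \emph{width} is $N\Delta\phi/\pi$.
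We have $|\alpha_{n+k}-\alpha_n-k\pi\omega|<\pi$ and
$\psi_{n+1}-\psi_n=O(\ell)$. Taking $k=N$ gives
$\psi_n=\pi\omega/2+O(1/N)$. So the modification of the action is irrelevant,
and on leaves
\begin{equation}\label{macro}
 Y=N^2\omega+O(N).
\end{equation}
Let $\xi^\omega$ be the lowest leaf passing above $(0,0)$. By the ordering, it
passes above $(n,j)$ exactly when $j\leq n\omega$. Each gap therefore contains
one kink every $q$ steps.

\begin{lem}\label{birk}
\begin{enumerate}
\item[(a)] Leaves stay at distance at least $c$ from the kinks. For some
$c_1>0$, they have $|p|\geq c_1/N$ whenever $|\sin\phi|\leq c_1$.
\item[(b)] Each kink is at the centre of its gap.
\item[(c)] Consecutive leaves have $|v|\leq C$. If $q\leq N$, gaps have width
$N/q+O(1)$. If $q\geq N$, a gap whose nearest kink is $t$ units away has width
at most $Ce^{-\kappa t}$, and at least $c$ when $t\leq c$.
\end{enumerate}
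\end{lem}
We choose $c_0\ll c_1^2$, so that leaves are tame orbits.
\begin{proof}
(a) Perturb $\alpha_n$ by $\pm\frac\epsilon N(1-|n|/N)_+$ and add the two
changes of the action. By semiconvexity the loss is at most $C\epsilon^2/N^3$.
If $|\phi_0|\leq\epsilon/2N$, the corner of $|\sin\phi_0|$ gains
$c\epsilon/N^3$. This is impossible for small $\epsilon$.

By the ordering, $\alpha_n-\alpha_{n-1}-\pi$ has constant sign, and so does
$p_n$. Near $p=0$, $\sin\phi=0$, equations \eqref{XY} describe a motion with
velocity $Y-N^2$, under a nearly constant force directed towards $X=0$. If
$|p|<c_1/N$ and $|\sin\phi|\leq c_1$, the velocity would change sign within
$Cc_1N$ steps, in one of the two directions of time.

(b) By \eqref{unique}, the leaves of $\omega$ are unique. They are thus
preserved by the symmetry $\phi_n\mapsto-\phi_{-n}$.

(c) For consecutive leaves, $\Delta p$ is periodic and does not keep a strict
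sign. It is nondecreasing, except for a change $O(\ell)$ around each kink.
Hence $|v|\leq C$, and the width changes by $O(1/N)$ per step. The widths of a
gap over one period add up to $N$. This gives the width for $q\leq N$, and a
bounded width for $q\geq N$. The lower bound follows from (a). The decay is
Lemma~\ref{hyp}, applied backwards while $\Delta p<0$ and forwards afterwards.
\end{proof}

A fraction with $q\geq N$ is called a \emph{barrier}. Let $h(\omega)$ be the
height of $\xi^\omega$ at time $0$, and let $\cH$ be the set of these heights
over all barriers.

\begin{lem}\label{near}
Let $\xi$ be a leaf of a barrier, and let $(x,v)$ be the position of an orbit
relative to $\xi$. Let $d\leq CN$.
\begin{enumerate}
\item[(a)] In one unit of time, at most $C(1+d)$ kinks are within distance $d$
of $\xi$.
\item[(b)] If $|x_0|+|v_0|\leq d$, then $|x_n|+|v_n|\leq C(1+d)$ for
$|n|\leq N$.
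\item[(c)] For each $C_0$ there is $C_1$ such that, if $|x_0|\leq C_0$ and
$|v_0|\geq C_1$, then $x$ runs through $[-3C_0,3C_0]$ in the direction of
$v_0$, and meanwhile $|v-v_0|\leq C_1/2$.
\end{enumerate}
\end{lem}
\begin{proof}
The kinks met in $cN$ steps lie in different gaps, which have width at least
$c$ throughout these steps. This gives (a). By (a) and \eqref{rough}, $v$
changes by at most $C(1+\sup|x|)$ in one unit. This gives (c). Over $\epsilon$
units it yields $\sup|x|\leq2d+C\epsilon(1+\sup|x|)$, and (b) follows by
iteration.
\end{proof}

\subsection{Returns to the kinks}

Let $\Sigma=\{|X|\leq A\}$, where $X$ is taken modulo $N$ and $A$ is any
sufficiently large constant. A \emph{visit} means a visit to $\Sigma$. Its
\emph{depth} is the distance from its height to $\cH$. The statements below
also hold for negative times, with the same proofs.

\begin{lem}\label{barrier}
\begin{enumerate}
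\item[(a)] Let $(X,Y)$ and $(X',Y')$ lie on leaves of barriers
$\omega\leq\omega'$. If $|X-X'|$ is bounded, then $Y\leq Y'+C$.
\item[(b)] Between consecutive visits, $Y$ varies by $O(N)$. If their heights
are $y_1\leq y_2$, in either order, then $\cH$ does not meet
$(y_1+C,y_2-C)$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Otherwise, by Lemma~\ref{near}(c), a leaf of $\omega'$ would cross a leaf
of $\omega$ downwards.

(b) We first show that an orbit outside $\Sigma$ crosses the leaves of a
barrier in one direction only. Suppose for instance that it goes up and then
down, and let $\xi$ be the highest leaf that it reaches. It enters and leaves
the gap above $\xi$ by crossing $\xi$. Gaps have bounded width and consecutive
steps have nearly equal lengths, so it stays within distance $C<A$ of $\xi$
from entrance to exit. Being outside $\Sigma$, it has the itinerary of $\xi$.
At the entrance $\Delta\alpha\geq0$ and $\Delta p>0$. These inequalities
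persist, so there is no exit, a contradiction.

Now consider $v$ relative to the nearest leaf. By (a) and
Lemma~\ref{near}(c), it cannot take both a value below $-C$ and a value above
$C$ without crossings in both directions. The first and last steps may be
discarded here, since consecutive steps have nearly equal lengths. At a visit
this relative velocity is $Y-h(\omega)+O(1)$, which gives the second claim. At
all times it is $Y-N^2\omega+O(N)$, which gives the first.
\end{proof}

Large changes of height are thus possible only across holes in $\cH$, which we
now describe. When barriers $\omega'$ tend to a real number $\omega$ from the
right or from the left, the itinerary of $\xi^{\omega'}$ converges. By
\eqref{unique}, $\xi^{\omega'}$ converges to an orbit $\eta^+$ or $\eta^-$,
with initial height $h^\pm$. We call $\omega=i/q$ a \emph{resonance} if its
\emph{size} $R=N/q$ exceeds a large constant.

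\begin{lem}\label{res}
Every sufficiently long interval disjoint from $\cH$ lies in $[h^-,h^+]$ for
some resonance. Moreover, every resonance has the following properties.
\begin{enumerate}
\item[(a)] $h^+-h^-\asymp R$, and $\cH$ does not meet $(h^-+C,h^+-C)$.
\item[(b)] Consider a visit at time $0$ with height at distance $d\leq R/C$
from $h^+$ or $h^-$. It may be followed by visits to the kinks $(kq,ki)$,
$k\leq C$, during which the height changes by $O(1)$ and $X$ moves by steps at
most $A/4$. We call such a group of visits an \emph{approach}. The next visit
comes after $\tau\geq c\log(R/(1+d))$ units, with height within $C(1+d)$ of
$h^+$ or $h^-$.
\item[(c)] If $d\geq C$, then $\tau\leq C\log R$. If in addition the initial
height is $h^+-d$, the new height is near $h^-$.
\item[(d)] The intervals $[h^++\sqrt R,h^++4\sqrt R]$ and
$[h^--4\sqrt R,h^--\sqrt R]$, called \emph{zones} of size $R$, consist of
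heights of bounded depth.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\omega=i/q$, let $\xi^+=\xi^\omega$, and let $\xi^-$ be the leaf just
below. The orbit $\eta^\pm$ has the itinerary of $\xi^\pm$ in the future and of
$\xi^\mp$ in the past. By \eqref{unique} and Lemma~\ref{birk},
$h^+-h^-=O(1+R)$, and $h^+-h^-\asymp R$ for large $R$. For irrational $\omega$
we have $\eta^+=\eta^-$. Since $h$ is increasing up to a bounded error
(Lemma~\ref{barrier}(a)), this proves the first statement and (a).

(b) Suppose that the height is near $h^+$. The kinks closest to $\xi^+$ form
two rows, at $x=\pm R/2+O(1)$. Our orbit starts near the lower row with
$v\asymp R$. By \eqref{rough}, in $q$ steps $v$ changes by $O(1)$ and $x$ gains
an amount $\asymp1$. So the orbit leaves this row after $Cq$ steps. While it is
between the rows, it has the itinerary of $\xi^+$ and $|v|\leq CR$, with $C$
independent of $A$. It therefore cannot pass a row without a visit, and it keeps
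this itinerary until time $\tau$.

Let $\Theta\leq Ce^{C\tau}$ be the norm, in the variables
$(N\Delta\alpha,N^2\Delta p)$, of the matrix transporting its difference with
$\eta^+$ over this stretch. The difference grows from $O(1+d)$ to at least
$cR$. Hence $R\leq C(1+d)\Theta$, which bounds $\tau$ from below.

Let $\tilde\eta$ be the translate of $\eta^+$ (for the upper row) or of
$\eta^-$ (for the lower row) that passes by the kink visited at time $\tau$.
Before that time it has the itinerary of $\xi^+$. Let $d'$ be the difference of
heights between our orbit and $\tilde\eta$ at time $\tau$, and define
$\tilde\Theta$ as above. If $d'$ is large, this difference enters the backward
expanding cone at once. Its initial size is $O(R)$, so
$d'\tilde\Theta\leq CR$.

Both $\eta^+$ and $\tilde\eta$ are asymptotic to $\xi^+$. After $t$ units they
differ by $|\Delta\alpha|+N|\Delta p|\leq C(e^{-\kappa t}+e^{-\kappa(\tau-t)})$.
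Replacing coefficients one at a time, as in Lemma~\ref{dist}, costs $C/N$ times
this quantity at each step. Thus $\tilde\Theta\asymp\Theta$, and
$d'\leq C(1+d)$.

(c) If $d$ is large, the difference with $\eta^+$ enters the expanding cone at
once. It then keeps its sign and grows exponentially. If it is negative, the
orbit returns to the lower row.

(d) Otherwise an orbit $\eta^\pm$ of another resonance $i'/q'$ would start
within $5\sqrt R$ of $h^+$ or $h^-$. By (b), the sequence
$k_n=\lfloor\phi_n/\pi\rfloor$ along it would satisfy both $k_{n+q}=k_n+i$ and
$k_{n+q'}=k_n+i'$ on an interval of length $cN\log R>q+q'$. Summing the first
relation over $q'$ consecutive indices and the second over $q$ gives
$q'i=qi'$, a contradiction.
\end{proof}

For $h\in\cH$ let $B(h,H)=\{|X|\leq H,\ |Y-h|\leq H\}$. By Lemma~\ref{near},
\begin{equation}\label{mult}
 \text{an orbit is in }\textstyle\bigcup_hB(h,H)
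 \text{ at most $C_H$ times per unit.}
\end{equation}
Put $n_0=(\log N)^{3/2}$. Then $e^{-\kappa n_0}$ is smaller than any power of
$1/N$, whereas $e^{C\sqrt{n_0}}=N^{o(1)}$.

\begin{lem}\label{tail}
Let $1\leq n\leq10n_0$, and allow constants to depend on $H$. For $|k|\leq nN$,
an orbit starting in $B(h,H)$ makes at most $e^{C\sqrt n}$ visits. It is tame,
and so is any orbit whose abscissa stays at bounded distance from it. For
$r\leq1$,
\[
 m\{z\in B(h,H):\cl_k(z)\leq r\text{ for some }|k|\leq nN\}\leq e^{C\sqrt n}r.
\]
\end{lem}
\begin{proof}
We may take $A\geq H$. Suppose that the orbit reaches a large depth $d$. This
happens in a resonance of size $R\geq cd$. By Lemma~\ref{barrier}(b), the orbit
has stayed in this resonance since its last visit of bounded depth. By
Lemma~\ref{res}(b), reaching depth $\sqrt d$ took at least $c\log d$
approaches, at intervals of at least $c\log d$ units. Hence all depths are at
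most $e^{C\sqrt n}$. Lemma~\ref{near} now bounds the number of visits. By
Lemma~\ref{barrier}(b), all heights that can be visited from $B(h,H)$ are
covered by $e^{C\sqrt n}$ unit intervals. The points with such a height and
clearance at most $r$ have measure at most $e^{C\sqrt n}r$. Invariance and
\eqref{mult} give the estimate.

An orbit entering $\{|p|<2c_0/N,\ |\sin\phi|<2c_0\}$ makes, within one unit, a
visit with $|p|\leq C\sqrt{c_0}/N$, by \eqref{XY}. This visit has depth at
least $cN$ by Lemma~\ref{birk}(a), which is excluded. Finally, two orbits with
bounded $x$ have $\Delta p=o(1/N)$, since $\Delta p$ changes by $O(\ell)$ per
step. This gives tameness.
\end{proof}

\subsection{The limit dynamics}\label{ss:limit}

Take a sequence $\ell\to0$ and leaves $\xi$ of barriers. Along a subsequence,
the functions $t\mapsto\frac\pi2|\sin\phi_{Nt}|$ on $\xi$ have a weak limit
$a(t)$. By Lemma~\ref{near}(a), we may also assume that the relative positions
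$(n/N,Ni-X_n)$ of the kinks converge to a locally finite family
$(t_\lambda,x_\lambda)$. These points are distinct, by Lemma~\ref{birk}(a). By
\eqref{fine}, for almost every initial position relative to $\xi$, the orbit
converges to the solution of
\begin{equation}\label{model}
 \ddot x=a(t)x-\sum_\lambda j_\lambda\,\delta_{t_\lambda},\qquad
 j_\lambda=1_{\{0<x_\lambda<x(t_\lambda)\}}-1_{\{x(t_\lambda)<x_\lambda<0\}}.
\end{equation}

For a typical barrier this limit is explicit. We regard a real number $\omega$
as a barrier by rounding it to a fraction with a prime denominator larger than
$N^{10}$. Label the kinks by the unimodular lattice
\[
 \Gamma_\omega=\{(t,\zeta)=(n/N,\,N(i-n\omega)):(n,i)\in\Z^2\}.
\]
The itinerary of a leaf is then given by a horizontal line. If $\omega$ is
uniform in a fixed interval, the law of $\Gamma_\omega$ tends to the Haar
measure on unimodular lattices. This is the equidistribution of arcs of long
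closed horocycles \cite{Str04}. By Skorokhod's representation theorem, we may
assume that $\omega$ tends to an irrational number and $\Gamma_\omega$ to a
lattice $\Gamma$ with no nonzero vector on the axes.

Then $a\equiv1$, by equidistribution of the irrational rotation. The width of
the gap containing $\lambda$ tends to $\frac12e^{-|t-t_\lambda|}$, the bounded
solution of $\ddot x=x-\delta_{t_\lambda}$. Lemma~\ref{birk}(b),(c) allows us
to add up these widths. For $\xi=\xi^\omega$ and $\zeta_\lambda>0$ we get
\begin{equation}\label{position}
 x_\lambda=\frac14+\frac12\sum_{\lambda'\in\Gamma,\
 0<\zeta_{\lambda'}<\zeta_\lambda}e^{-|t_\lambda-t_{\lambda'}|},
\end{equation}
and similarly for $\zeta_\lambda\leq0$. Thus \eqref{model} depends only on
$\Gamma$.

Let $h(\omega,X)$ be the height of a point of the barrier $\omega$ whose
abscissa is closest to $X$. We have $h(\omega,0)=h(\omega)+O(1)$.

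\begin{lem}\label{uniform}
Let $\omega$ be uniform in an interval $I$, and let $y'$ be independent and
uniform in $[0,L]$. As $\ell\to0$ and then $L\to\infty$, the law of
$h(\omega,X)+y'$ approaches the uniform law on $N^2I$ in total variation,
uniformly in $X$.
\end{lem}
\begin{proof}
Let $\xi$ and $\xi'$ be the leaves of $\omega$ and $\omega'=\omega+L/N^2$
closest to $X$ at time $0$. In a translate of $\Gamma$, their itineraries are
given by lines $\zeta=0$ and $\zeta=\zeta_0+Lt$. By adding widths, we see that
a kink is at bounded distance from a leaf if and only if it is at bounded
distance from its line. Such kinks occur in every unit of time. So in every
unit, $\xi'$ passes near a leaf of $\omega$ with label $\zeta_0+Lt+O(1)$. As
$\xi'$ crosses the leaves of $\omega$ upwards only, $\zeta_0$ is bounded and
$\xi'-\xi$ grows at most linearly. These bounds depend on $\Gamma$ and $L$, but
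not on $\ell$.

Hence any limit of $\xi'-\xi$ is the solution
$x(t)=\frac12\sum j_\lambda e^{-|t-t_\lambda|}$ of \eqref{model}, where the sum
is over the lattice points between the two lines. Vertical translations of
$\R^2/\Gamma$ are uniquely ergodic, so we may replace sums by integrals as
$L\to\infty$:
\[
 x(0)=\zeta_0+o(L+|\zeta_0|),\qquad \dot x(0)=L+o(L+|\zeta_0|).
\]
Since $|x(0)|\leq C$, we obtain
$h(\omega',X)-h(\omega,X)=L+o(L)$ in probability.

Now let $\omega$ run through a grid of mesh $L/N^2$ with a random offset. Most
of the intervals $[h(\omega,X),h(\omega',X)]$ have length $L+o(L)$. By
Lemma~\ref{barrier}(a), they become disjoint when shortened by a constant. By
\eqref{macro}, they therefore fill most of $N^2I$.
\end{proof}

For $y_1<y_2$, a \emph{passage} is an orbit segment from a visit of height at
most $y_1$ to a visit of height at least $y_2$, all intermediate visits having
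heights in $(y_1,y_2)$. The \emph{flux} $\Phi(y_1,y_2)$ is the $m$-measure of
the starting points of passages. A height $y$ is \emph{$d_0$-typical} if, for
all $d\in[d_0,N]$, both $[y-d,y]$ and $[y,y+d]$ contain a zone of size at least
$d^{1/10}$.

\begin{prop}\label{typical}
Let $\psi$ be uniform in a subinterval of $J$, let $y=\psi/2\ell$, and let
$\epsilon>0$.
\begin{enumerate}
\item[(a)] For some $d_0$, the height $y$ is $d_0$-typical with probability at
least $1-\epsilon$.
\item[(b)] For each $L>0$, $\Phi(y,y+L)/\sin\psi$ converges in law as
$\ell\to0$, to a variable $\Phi_L$ whose law does not depend on the
subinterval.
\item[(c)] For some $H$, all points with $\psi\in J$, outside a set of
$\mu$-measure $\epsilon$, enter $\bigcup_hB(h,H)$ within $H$ units.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{uniform}, up to an arbitrarily small error we may take
$y=h(\omega)+y'$, with $\omega$ uniform and $y'$ uniform in a bounded interval.

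(a) Consecutive Farey fractions of order $Q$, with denominators $q\leq q'$, are
at distance at most $2/(qQ)$. So the Farey arcs longer than $\beta$ have total
length at most $C/(\beta Q^2)$. Hence $(\omega,\omega+k/N^2)$ contains a
resonance of size $R\geq k^{1/4}$, except with probability $Ck^{-1/2}$. The
increment $h(\omega+k/N^2)-h(\omega)$ is at least $-C$ and has mean $O(k)$. So
it is at most $k^2$, except with probability $C/k$. When both hold,
$R\leq Ck^2$ and the upper zone lies in $[y,y+Ck^2]$, for large $k$. Sum the
exceptional probabilities over large dyadic $k$, and argue in the same way
below $y$.

(b) By (a) and Lemma~\ref{barrier}(b), passages start and end at bounded
distance from $[y,y+L]$, with probability close to $1$. In the limit
\eqref{model}, the visits are the kinks with
$|x(t_\lambda)-x_\lambda|\leq A$. The height of such a visit, minus
$h(\omega)$, is its velocity relative to the leaf just above $\lambda$. Hence,
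for almost every $(\Gamma,y')$, the area of the starting points of passages
shorter than a given duration has a limit determined by $(\Gamma,y')$.

Long passages contribute little. Those with more than $k$ intermediate visits
have measure at most $CL/k$, since these visits are distinct points of a set of
measure $CL$. By Kac's formula, the points of $\Sigma$ that need more than
$\tau$ units to return have measure at most $Z/\tau N$. This is $O(1/\tau)$ per
unit of height, on average.

(c) By Lemma~\ref{uniform}, most points are at bounded distance from a leaf of
a barrier whose lattice lies in a compact set. Within a bounded time, this leaf
passes at bounded distance from a kink. Apply Lemmas~\ref{near}(b)
and~\ref{barrier}(a).
\end{proof}

\section{A Poincar\'e inequality for unstable curves}\label{s:poincare}

\subsection{A Markov chain and its energy}

A \emph{state} $W$ is a $u$-curve with a probability density $\nu_W$. We define
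a Markov chain of states $W_n$ with marked points $z_n\in W_n$. At each step we
apply $T$ and cut the curve where the itinerary changes. We also cut it at the
points of an independent Poisson process of intensity $|{\rm d}\alpha|$; this
keeps curves short. We retain the piece containing the marked point, with the
conditional measure.

With probability $N^{-60}$ we \emph{restart} instead. We choose a new point
according to $\mu$. The new state is its element in a fixed partition into
curves with constant collision point and $\psi$-length about $N^{-2}$, with the
conditional measure of $\mu$. These curves have $s=\sin\psi$.

Consider the stationary version of this chain, and let $\cF_n$ be generated by
the states up to time $n$. Then $z_n$ has law $\mu$, and its conditional law
given $\cF_n$ is $\nu_{W_n}$. We write $\Pi$ for $Z$ times the law of the
chain, so that $\Pi$ projects to $m$. The \emph{rate} of an event is the
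$\Pi$-measure of its occurrence at time $0$. Restarts have rate $O(N^{-57})$.
Their contribution is absorbed in the error terms below.

Let $G$ be a nonconstant polynomial in $p$, and set
\[
 \delta=\ell^{5/2},\qquad g=\delta\sum_{k\geq0}(1-\delta)^kG(p_k),\qquad
 u(W)=\int g\dd\nu_W,\qquad u_n=u(W_n).
\]
These functions are bounded. Since $g=\delta G+(1-\delta)g\circ T$,
\begin{equation}\label{drift}
 \E(u_1-u_0\mid\cF_0)=\delta\,\E(u_0-G(p_0)\mid\cF_0)+O(\delta^2).
\end{equation}
Let $e_k=(u_{k+1}-\E(u_{k+1}\mid\cF_k))^2$. Note that
$\delta Z\sim\frac{\sqrt\pi}2\ell$. By stationarity,
\begin{equation}\label{energy}
 \int e_0\dd\Pi=2\delta Z\,\E\bigl(u_0(G(p_0)-u_0)\bigr)+O(\delta^2Z)=O(\ell).
\end{equation}
Write $\E_W$ for the chain started at $W$, and define the local energies
\begin{gather*}
 \cE(W)=N^{-6}+\sum_{0\leq k\leq3n_0N}(1+k/N)^{-2}\,\E_We_k,\\
 E(h,H)=\sum_{|n|\leq H}\int1_{\{W_0\subset T^{nN}B(h,H)\}}\,\cE(W_0)\dd\Pi .
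\end{gather*}
Let $\cH_0$ be a maximal $1$-separated subset of $\cH$. By \eqref{mult},
\begin{equation}\label{sumE}
 \sum_{h\in\cH_0}E(h,H)\leq C_H\Bigl(\int e_0\dd\Pi+N^{-4}\Bigr).
\end{equation}
The aim of this section is to bound the oscillation of $u$ near height $h$ by
$E(h,H)^{1/2}$.

\subsection{The Hopf argument with energy}

Let $n_*=N^6$, and discard the points with $\sin\psi_k<N^{-201}$ for some
$k\leq n_*$. Two points are \emph{matched} if they have the same itinerary on
$[1,n_*]$ and the same $\alpha_{n_*}$. Pulling back the segment joining their
images shows that they are joined by an $s$-curve with constant itinerary. We
call the set of points matched with $z$ its \emph{stable curve}.

Let $\cN_n$ be the set of points such that, for some $1\leq k\leq n_*$,
\[
 \cl_k\leq e^{-\frac\kappa2\max(n,k/N)}+N^{-200}
 \quad\text{or}\quad\sin\psi_k\leq N^{-200}.
\]
Use Lemma~\ref{tail} for $k\leq n_0N$, and invariance for larger $k$. For
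$|j|\leq HN$ this gives
\begin{equation}\label{rare}
 m(\cN_n\cap T^jB(h,H))\leq C_H(e^{-\kappa n/3}+N^{-150}).
\end{equation}

\begin{defn}
A state $W$ is \emph{$K$-good} if:
\begin{itemize}
\item $W\subset T^jB(h,K)$ for some $h\in\cH$ and $|j|\leq KN$;
\item its length and $Ns$ lie in $[1/K,K]$, and $\log s$ and
$\log({\rm d}\nu_W/{\rm d}\alpha)$ are $K$-Lipschitz along it;
\item $\nu_W(\cN_n)\leq K(e^{-\kappa n/4}+N^{-20})$ for all $n\leq n_0$.
\end{itemize}
\end{defn}

\begin{lem}\label{most}
Fix $H,n\geq1$. Let $|j|\leq nN$, and restrict $\Pi$ to
$\{z_0\in T^jB(h,H)\}$.
\begin{enumerate}
\item[(a)] Let $r\leq1$. Outside measure $e^{C_H\sqrt n}r+N^{-50}$, both $W_0$
and the stable curve of $z_0$ extend by $r$ on each side of $z_0$.
\item[(b)] Outside measure $N^{-50}$, $\log s$ and
$\log({\rm d}\nu_{W_0}/{\rm d}\alpha)$ are $C$-Lipschitz on the part of $W_0$
at bounded distance from $z_0$.
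\item[(c)] For each $\epsilon>0$ there is $K$ such that, outside measure
$\epsilon$, $W_0$ is $K$-good and has $c\leq Ns\leq C$.
\end{enumerate}
\end{lem}
\begin{proof}
Outside measure $N^{-51}$, the last restart was between $n_0N$ and $N^{61}$
steps ago, and $\min(\cl_k,\sin\psi_k)>N^{-200}$ from then until time $n_*$.
Going back $k\leq n_0N$ steps contracts arcs of $W_0$ by $Ce^{-\kappa k/N}$.
Before that, their lengths are smaller than any power of $1/N$. The two parts
of Lemma~\ref{dist} now give (b).

Suppose that $W_0$ ends within $r$ of $z_0$. Then $z_{-k}$ was within
$Cre^{-\kappa\min(k/N,n_0)}$ of a cut made at some time $-k$, or of an end of
the initial curve. Poisson cuts contribute $Cr$, and the initial curve a
negligible amount. Changes of itinerary contribute at most
$\sum_ie^{C\sqrt{n+i}}re^{-\kappa i}$, by Lemma~\ref{tail}. The stable curve is
treated in the same way. This proves (a).

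Outside measure $o(1)$, there was no flat collision in the last unit, so
$Ns\asymp1$. An arc of length $K$ then escaped the Poisson cuts with
probability at most $e^{-cK}$. Curves of bounded length lie in the image of a
larger box, by Lemma~\ref{near}(b). Now \eqref{rare} and Markov's inequality
give (c).
\end{proof}

The next lemma replaces the usual coupling argument. Its point is that nothing
is required of the unmatched part of the curves.

\begin{lem}\label{hopf}
Let $W,W'$ be $K$-good states in the same set $T^jB(h,K)$. Suppose that the
points of $W$ matched with points of $W'$ have $\nu_W$-measure at least $1/K$.
Then
\[
 |u(W)-u(W')|^2\leq C_K\bigl(\cE(W)+\cE(W')\bigr).
\]
\end{lem}
\begin{proof}
Constants may depend on $K$. Let $f$ be the indicator of the matched points of
$W$, and let $f'\nu_{W'}$ be the image of $f\nu_W$ under the matching. For a
matched pair $z,z'$,
\begin{equation}\label{jac}
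 f'(z')=\frac{({\rm d}\nu_W/{\rm d}\alpha)(z)}
             {({\rm d}\nu_{W'}/{\rm d}\alpha)(z')}\cdot
        \frac{\Lambda_{n_*}(z')}{\Lambda_{n_*}(z)}\asymp1,
\end{equation}
by Lemma~\ref{dist}. Moreover $|g(z)-g(z')|\leq C\delta$. It is therefore
enough to show that
\begin{equation}\label{goal}
 \Bigl|\int f\,(g-u(W))\dd\nu_W\Bigr|\leq C\,\cE(W)^{1/2},
\end{equation}
and likewise for $f'$ on $W'$. Let $f_k=\E_W(f(z_0)\mid\cF_k)$. We claim that
\begin{equation}\label{approx}
 \|f(z_0)-f_{3nN}\|_{L^2}\leq C(e^{-cn}+N^{-10}),\qquad n\leq n_0,
\end{equation}
and likewise for $f'$.

Assume this, and let $k_2=3n_0N$. Along an orbit, $g$ changes by $O(\delta)$
per step. So the integral in \eqref{goal} is
$\E_W(f_{k_2}(u_{k_2}-u_0))+O(N^{-3})$. By \eqref{drift} and the orthogonality
of martingale increments, it is bounded by
\[
 \sum_{n<3n_0}\|f(z_0)-f_{nN}\|_{L^2}
 \Bigl(\sum_{nN\leq k<(n+1)N}\E_We_k\Bigr)^{1/2}+CN^{-3}.
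\]
The Cauchy--Schwarz inequality gives \eqref{goal}.

It remains to prove \eqref{approx}, for large $n$. Call a point \emph{safe} if
it is outside $\cN_n$ and at distance at least $e^{-\kappa n/2}$ from the ends
of its curve. By \eqref{jac}, unsafe points and their partners have measure at
most $C(e^{-\kappa n/4}+N^{-20})$. Let $V\subset W$ be the preimage of
$W_{3nN}$. Except with probability $Ce^{-cn}$, the curve $T^{(n+1)N}V$ has
length at most $e^{-\kappa n}$. Indeed, a longer arc expands and is cut by the
Poisson process before time $3nN$.

Suppose that such a short $V$ contains a safe point $\hat z$ with a safe
partner $\hat z'$, and let $z\in V$ be safe. We show that $z$ is matched.
Choose a time $k_1\in[nN,(n+1)N]$ as far as possible from flat collisions. By
Lemmas~\ref{tail} and~\ref{hyp}, at this time all the curves involved have
$c\leq|{\rm d}Y/{\rm d}X|\leq e^{C\sqrt n}$. The images of $z,\hat z,\hat z'$
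are then within $e^{-\kappa n+C\sqrt n}$ of each other. Since $\hat z'$ is
safe, $T^{k_1}W'$ extends by $ce^{-\kappa n/2}$ on each side of
$T^{k_1}\hat z'$, with constant past itinerary. Since $z$ is safe, the curve
through $T^{k_1}z$ with constant future itinerary and constant $\alpha_{n_*}$
extends as far. The two curves meet, within distance $e^{-\kappa n+C\sqrt n}$.
This gives a partner $z'$ of $z$.

Next, $f'(z')=f'(\hat z')+O(e^{-cn})$. To see this, split each $\Lambda_{n_*}$
in \eqref{jac} at time $k_1$. Before $k_1$, compare $z$ with $\hat z$ and $z'$
with $\hat z'$, by Lemma~\ref{dist}. After $k_1$, compare each point with its
partner. Their slopes at time $k_1$ have ratio $1+O(e^{-cn})$, by
Lemmas~\ref{hyp} and~\ref{dist} on $[k_1/2,k_1]$.

The argument is symmetric in $W$ and $W'$. So on a short piece of either curve
there are two possibilities. Either the weight is constant up to $O(e^{-cn})$
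on the safe points, or it vanishes outside the unsafe points and their
partners. This proves \eqref{approx}.
\end{proof}

\subsection{The inequality in a box}

Let $\bar u(h)$ be a median of $u_0$ on $\{z_0\in B(h,A)\}$.

\begin{prop}\label{poincare}
For all $H\geq A$ and $\epsilon>0$ there is $H'$ such that, for small $\ell$
and all $h\in\cH$,
\[
 \Pi\bigl\{z_0\in B(h,H):|u_0-\bar u(h)|^2>H'E(h,H')\bigr\}\leq\epsilon .
\]
\end{prop}
\begin{proof}
Otherwise there are counterexamples with $H'\to\infty$ and $\ell\to0$. Write
$E=E(h,H')$ and $B=B(h,H+1)$. With a suitable sign, the function
\[
 w=\min\bigl(1,(u-\bar u(h))_\pm/\sqrt{H'E}\bigr)
\]
takes each of the values $0$ and $1$ on a part of $\{z_0\in B(h,H)\}$ whose
measure is bounded below.

\emph{Step 1: nearby orbits.} Couple two copies of the chain with
$z_0,z_0'\in B$, each with law at most $C\Pi$. We claim that for $n\in\Z$ and
small $r$,
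\begin{equation}\label{star}
 \limsup\int|w(W_0)-w(W_0')|\,1_{\{|T^{nN}z_0-T^{nN}z_0'|\leq r\}}
 \leq Ce^{C\sqrt{|n|}}r.
\end{equation}
By Lemma~\ref{most}(a), outside a set of this measure, $W'_{nN}$ and the stable
curve of $z_{nN}$ extend by $Cr$ on both sides. Consider the points of $W_{nN}$
within $r$ of $z_{nN}$ whose stable curves extend by $Cr$. They are matched
with points of $W'_{nN}$. The point $z_{nN}$ is one of them, and it is
distributed according to $\nu_{W_{nN}}$. So they have measure at least $1/K$,
outside a set that is small for large $K$.

Outside another small set, all four states at times $0$ and $nN$ are $K$-good.
By Markov's inequality, their energies $\cE$ are $O(E)$ in probability. So are
$|u_{nN}-u_0|^2$ and its analogue for the second chain, by the martingale
property. Lemma~\ref{hopf} gives $|u(W_0)-u(W_0')|^2=O(E)$ in probability.
Since $H'\to\infty$, \eqref{star} follows.

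\emph{Step 2: compactness.} Take $n=0$, $z_0'=z_0+b$ for a small vector $b$,
and conditionally independent states. The case $b=0$ shows that $w(W_0)$ is
asymptotically a function of $z_0$. The general case shows that these functions
are relatively compact in $L^1$, after centring the boxes. Along a subsequence
they converge to a nonconstant function $w_\infty$, and the dynamics near the
barrier of height $h$ converges to a system \eqref{model}.

\emph{Step 3: the limit is constant.} By Lemma~\ref{hyp}, the equation
$\ddot x=a(t)x$ has at time $0$ a stable direction $b_s$ and an unstable
direction $b_u$, of finite negative and positive slope. If $z$ and $z+rb_s$
have the same future itinerary in \eqref{model}, they are within
$Ce^{-\kappa n}$ at time $n$. By \eqref{star} with $n\to\infty$, we get
$w_\infty(z)=w_\infty(z+rb_s)$ for almost all such $z$.

Otherwise, let $\lambda$ be the first kink separating them. Then
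$|x(t_\lambda)-x_\lambda|\leq Cre^{-\kappa t_\lambda}$. By Lemma~\ref{tail},
the points $z$ with $t_\lambda\geq n$ have measure at most $Ce^{-cn}r$. Those
with $t_\lambda<n$ are within $Cr$ of finitely many lines
$\{x(t_\lambda)=x_\lambda\}$, one for each kink and each earlier itinerary.
Call these \emph{future lines}. Letting $r\to0$ and then $n\to\infty$, we see
that $\partial_{b_s}w_\infty$ is a finite measure carried by the future lines.
Likewise $\partial_{b_u}w_\infty$ is a finite measure carried by countably many
\emph{past lines}.

Future lines have negative slope and past lines have positive slope, except
when $t_\lambda=0$. In that case they are vertical, and different kinks give
different lines. So no line is of both kinds.

Thus $w_\infty$ has bounded variation, and its gradient is carried by these
lines. On a line, the gradient equals the jump times the normal times length
\cite[Theorem 3.77]{AFP00}. A future line is transverse to $b_u$ and is not
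charged by $\partial_{b_u}w_\infty$. Hence the jump across it vanishes. The
same holds for past lines. Therefore $w_\infty$ is constant, a contradiction.
\end{proof}

\subsection{Regeneration}

Proposition~\ref{poincare} has an exceptional set, on which we know nothing. We
now find a set of states where the inequality holds without exception, and
which a travelling orbit can hardly avoid. Let $\cR$ be the set of $K_0$-good
states contained in $\Sigma\cap B(h,K_0)$ for some $h\in\cH_0$. Choose one such
$h$ and call it the \emph{level} of the state. Let $\cR_h$ be the set of states
of level $h$.

\begin{prop}\label{regen}
Let $K_0$ be large, and consider a zone of size $R$. The trajectories that
start in $\Sigma$ at a height in the middle third of the zone, and do not enter
$\cR$ within $R^{1/4}$ units, have measure at most $C(R^{-200}+N^{-40})$.
\end{prop}
\begin{proof}
We may assume that $R$ is large. By Lemmas~\ref{barrier}(b) and~\ref{res}(d),
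the heights of visits move by $O(1)$ per unit in the zone. So these orbits
remain in the zone, and are tame, for $c\sqrt R$ units. The arc
$W_0\cap\Sigma$ has bounded diameter, by \eqref{rough}. We follow its
descendants. By Lemma~\ref{most}(a),(b), we may assume that it has length at
least $e^{-R^{1/10}}$ and bounded distortion. By Lemma~\ref{dist}, all
descendants have bounded distortion on unit arcs.

\emph{Growth.} Fix a large $\tau$. For $r_0$ small, an arc of length $r_0$
comes within distance $1$ of at most $C$ kinks in $\tau$ units, with $C$
independent of $\tau$. Indeed, if it had a flat collision in the last unit, it
was then contained in $\Sigma$, and Lemma~\ref{res}(b) applies. Otherwise it
expands by at most $Ce^{C\tau}$ until it first comes within distance $1$ of a
kink. At that moment it is contained in $\Sigma$, and Lemma~\ref{res}(b)
applies again. So the itinerary cuts it into at most $C$ pieces.

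Let $\cZ_j$ be the expectation of $\max(1,1/\text{length})$ after $j\tau$
units. The mass of a short piece, divided by its length, is comparable to the
density at its ends. Densities decrease by a factor $Ce^{-\kappa\tau}$ in
$\tau$ units. Summing over the old ends, the changes of itinerary and the
Poisson cuts gives
$\cZ_{j+1}\leq Ce^{-\kappa\tau}(\cZ_j+1/r_0)+C\tau$. Hence, for large $\tau$,
\begin{equation}\label{growth}
 \cZ_j\leq2^{-j}\cZ_0+C,\qquad
 \mathbb P\bigl(\cl_k\leq r\text{ for some }j\tau N<k\leq(j+1)\tau N\bigr)
 \leq C\cZ_jr .
\end{equation}
The second bound follows from the same count of kinks.

\emph{Attempts.} Start from a curve of length at least $e^{-R^{1/10}}$, and
wait $CR^{1/10}$ units, until $\cZ_j\leq C$. With probability at least $1/2$,
the marked point is then at distance at least $c$ from the ends of its curve,
and has clearance at least $c$ for three more units. By Lemma~\ref{res}(c), it
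begins a new approach between $2$ and $C\log R$ units later. Take the first
such approach, and stop at its first step with $|X|\leq A-1$. An arc of fixed
length around the marked point has not been cut by the itinerary. With
probability bounded below, the Poisson cuts leave a piece of this arc of
comparable length around the point.

The state is then \emph{nice}: it lies in $\Sigma$ and satisfies the first two
conditions of goodness with a fixed constant. By \eqref{growth}, the attempt
can be repeated, except with probability $Ce^{-R^{1/10}}$. There is time for
$R^{1/10}$ attempts. So a nice state is reached, except with probability
$Ce^{-cR^{1/10}}$.

\emph{The last condition.} On a nice state, the part of $\cN_n$ due to the
first $R^{1/4}$ units has measure at most $C(e^{-\kappa n/4}+N^{-20})$, by
\eqref{growth}. The rest lies in $\cN_{\max(n,R^{1/4})}$. By \eqref{rare} and
Markov's inequality, it obeys the same bound for all $n\leq n_0$, except on
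nice states of total measure $C\sqrt R(e^{-cR^{1/4}}+N^{-100})$. By
\eqref{mult}, the trajectories meeting such a state have at most $CR^{1/4}$
times this measure.
\end{proof}

Successive visits cannot jump over the middle third of a zone. So if $y$ is
$d_0$-typical and $d_0\leq d\leq N$, we obtain:
\begin{equation}\label{skip}
\parbox{0.85\textwidth}{Traversals of $[y,y+d]$ or $[y-d,y]$ by the heights of
visits, without entering $\cR$ at a level in this interval, have rate at most
$Cd^{-20}$.}
\end{equation}

\begin{prop}\label{global}
There is $H_1$ such that the following hold with $E(h)=E(h,H_1)$.
\begin{enumerate}
\item[(a)] $\int_{\{W_0\in\cR_h\}}|u_0-\bar u(h)|^2\dd\Pi\leq CE(h)$.
\item[(b)] For consecutive $h<h'$ in $\cH_0$,
$|\bar u(h')-\bar u(h)|^2\leq C(h'-h)(E(h)+E(h'))$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $W\in\cR_h$. For a fixed large $n$, half of its points are safe, in the
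sense of the proof of Lemma~\ref{hopf}. Their stable curves extend by a fixed
amount. The union $F$ of these arcs has $m(F)\geq c$, by \eqref{jac} applied to
vertical translates of $W$. Apply Lemma~\ref{most}(c) and
Proposition~\ref{poincare} with $\epsilon\ll c$. With Markov's inequality, they
give a good state $W'$ such that
\[
 \nu_{W'}(F)\geq c',\qquad |u(W')-\bar u(h)|^2+\cE(W')\leq CE(h).
\]
By Lemma~\ref{hopf}, $|u(W)-\bar u(h)|^2\leq C(\cE(W)+E(h))$. Integrate over
$\cR_h$.

(b) If $h'-h$ is bounded, apply Proposition~\ref{poincare} to a box containing
$B(h',A)$. Otherwise $h$ and $h'$ are near the ends $h^-$ and $h^+$ of a
resonance. By Lemma~\ref{res}(c), a set of measure at least $c$ in $B(h',C)$
reaches $B(h,C)$ within $C\log R$ units. This map has bounded multiplicity. By
Doob's inequality,
\[
 \E_W\max_{k\leq CN\log R}|u_k-u_0|^2\leq C(\log R)^2\,\cE(W).
\]
Apply Proposition~\ref{poincare} at both ends, with small $\epsilon$. This
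gives (b), since $(\log R)^2\leq C(h'-h)$.
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

\subsection{Compactness}

Extend $\bar u$ affinely between the points of $\cH_0$. By
Proposition~\ref{global}(b), \eqref{sumE} and \eqref{energy}, the functions
$\psi\mapsto\bar u(\psi/2\ell)$ are bounded in $H^1(J)$. Along a subsequence
they converge uniformly, and weakly in $H^1$, to a bounded function $U$.

\begin{lem}\label{strong}
In probability, $u_0-U(\psi_0)\to0$, and the diameter of $W_0$ in the
coordinates $(r,p)$ tends to $0$.
\end{lem}
\begin{proof}
By Proposition~\ref{typical}(c), most trajectories enter some $B(h,H)$,
$h\in\cH_0$, within $H$ units. The claim on the diameter then follows from
Lemma~\ref{most}(c). During these $H$ units, $\psi$ changes by $o(1)$. So does
$u$, in probability, by \eqref{drift} and \eqref{energy}. By
Proposition~\ref{poincare} and \eqref{sumE}, the part of these boxes where
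$|u-\bar u(h)|>\epsilon$ has total measure $o(N^2)$. The probability of meeting
it within $H$ units is $HN\,o(N^2)/Z=o(1)$.
\end{proof}

Exhausting $(0,\pi)$ by intervals $J$, we obtain a bounded function
$U\in H^1_{\rm loc}(0,\pi)$ with $\int U\dd\mu=\int G\dd\mu$. Set
\[
 \cJ(\psi)=\frac{\sqrt\pi}{8\sin\psi}\int_\psi^\pi(G-U)\sin\psi'\dd\psi' .
\]
We shall prove Ohm's law $U'=\Omega\cJ$, with a universal constant $\Omega$.

\subsection{Ohm's law}

Fix a large $L$ and a height $y=\psi/2\ell$. Define a stationary adapted
process $\sigma_n\in\{0,1\}$, which records the side of $[y,y+L]$ last visited.
It is set to $1$ when $W_n\in\cR$ has level at least $y+L$, or when $W_n$ lies
above height $y+N^{3/2}$. It is set to $0$ when $W_n\in\cR$ has level at most
$y$, or when $W_n$ lies below $y-N^{3/2}$. Otherwise it is unchanged. Let
$\Phi^*$ be the rate of its upward jumps, which is also the rate of its
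downward jumps. Put
\[
 \cM(y)=\sup_{1\leq d\leq2N}\frac1d\sum_{h\in\cH_0,\ |h-y|\leq d}E(h).
\]

\begin{lem}\label{ohm}
If $y$ and $y+L$ are $d_0$-typical, then $\Phi^*\leq C$ and
\[
 \bigl|\Phi^*\,(\bar u(y+L)-\bar u(y))-2\ell\sin\psi\,\cJ(\psi)\bigr|
 \leq C(\Phi^*)^{1/3}\bigl(\cM(y)+\cM(y+L)\bigr)^{1/2}+o(\ell).
\]
Here $C$ depends on $d_0$ but not on $L$. If also $L\geq d_0^2$, then
\begin{equation}\label{sandwich}
 \Phi(y-\sqrt L,\,y+L+\sqrt L)-CL^{-10}\leq\Phi^*
 \leq\Phi(y+K_0,\,y+L-K_0)+o(1).
\end{equation}
\end{lem}
\begin{proof}
By stationarity, $\sigma_1u_1$ and $\sigma_0u_0$ have the same integral. Hence,
by \eqref{drift},
\[
 \int(\sigma_1-\sigma_0)u_1\dd\Pi
 =\delta Z\,\E\bigl(\sigma_0(G(p_0)-u_0)\bigr)+O(\delta^2Z)
 =2\ell\sin\psi\,\cJ(\psi)+o(\ell).
\]
The last equality uses Lemma~\ref{strong}, which also shows that
$\sigma_0-1_{\{\psi_0>\psi\}}\to0$ in probability.

The left side is the integral of $u$ over the states reached by upward jumps,
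minus the same for downward jumps. By \eqref{skip} and
Lemma~\ref{barrier}(b), the upward jumps that do not land in $\cR$ at a level
in $[y+L,y+L+N]$ have rate $O(N^{-20})$. For dyadic $d\leq N$, those that land
at distance about $d$ from $y+L$ have rate at most $\min(\Phi^*,Cd^{-20})$. In
particular $\Phi^*\leq C$. By Proposition~\ref{global}, the integral of
$|u-\bar u(y+L)|^2$ over the states of $\cR$ at these levels is at most
$Cd^3\cM(y+L)$. So replacing $u$ by $\bar u(y+L)$ costs at most
\[
 C\cM(y+L)^{1/2}\sum_dd^{3/2}\min(\Phi^*,d^{-20})^{1/2}
 \leq C(\Phi^*)^{1/3}\cM(y+L)^{1/2}.
\]
Downward jumps are treated in the same way.

Apart from the events of rate $O(N^{-20})$ above, each upward jump is preceded
by its own passage from $y+K_0$ to $y+L-K_0$. Conversely, by \eqref{skip}, a
passage from $y-\sqrt L$ to $y+L+\sqrt L$ enters $\cR$ below $y$ and later
above $y+L$, except at rate $CL^{-10}$. It then contains an upward jump. This
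proves \eqref{sandwich}.
\end{proof}

\begin{prop}\label{law}
We have $U'=\Omega\cJ$ almost everywhere, where
\begin{equation}\label{Omega}
 \Omega=\lim_{M\to\infty}\limsup_{L\to\infty}
 \E\min\Bigl(M,\frac1{L\Phi_L}\Bigr),\qquad 0<\Omega<\infty .
\end{equation}
\end{prop}
\begin{proof}
Let $\psi$ be uniform in a subinterval of $J$, and set
\[
 \nabla_L=\frac{\bar u(y+L)-\bar u(y)}{2\ell L},\qquad
 \Omega_L=\frac{\sin\psi}{L\Phi^*}.
\]
The variable $\nabla_L$ is bounded in $L^2$, uniformly in $L$, and tends weakly
to $U'$ as $\ell\to0$. By \eqref{sumE} and the Hardy--Littlewood maximal
inequality, $\cM(y)/\ell^2$ is tight.

First, $\int U(G-U)\dd\mu\neq0$. Otherwise \eqref{energy} would give
$\sum E(h)=o(\ell)$, so that $\nabla_L$ and $\cM/\ell^2$ would tend to $0$.
Then $U'=0$, and $\cJ=0$ by Lemma~\ref{ohm}. So $G=U$ would be constant. It
follows that $U\neq G$. Since $U$ and $G$ have the same mean, it also follows
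that $U$ is not constant.

From now on, limits are taken as $\ell\to0$ and then $L\to\infty$. By
Lemma~\ref{ohm} and Proposition~\ref{typical}(a),
\begin{equation}\label{local}
 \nabla_L/\Omega_L=\cJ+o(1)+O\bigl((L\Omega_L)^{-1/3}\bigr)
 \quad\text{in probability.}
\end{equation}
Take a closed interval on which $\cJ$ does not vanish. There \eqref{local}
shows that $\Omega_L$ is tight, and then that $\nabla_L/\cJ-\Omega_L\to0$ in
probability. As $\nabla_L$ is uniformly integrable, the mean of $U'/\cJ$ on
this interval differs from every limit point of $\E\min(M,\Omega_L)$ by a
quantity tending to $0$ as $M\to\infty$.

Put $m_M(L)=\E\min(M,1/(L\Phi_L))$. By \eqref{sandwich} and
Proposition~\ref{typical}(b),
\[
 m_M(L-2K_0)-o(1)\leq\E\min(M,\Omega_L)\leq m_M(L+2\sqrt L)+o(1).
\]
Hence the mean of $U'/\cJ$ equals $\Omega$, which is therefore finite. The
interval being arbitrary, $U'=\Omega\cJ$ almost everywhere on $\{\cJ\neq0\}$.

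The last display holds on every subinterval of $J$. Since $\Omega<\infty$, it
shows that $\Omega_L$ is tight on all of $J$. By \eqref{local},
$\nabla_L\to0$ in probability on $\{\cJ=0\}$, so $U'=0$ almost everywhere on
this set. Finally $\Omega>0$, because $U$ is not constant. The identity itself
shows that $\Omega$ does not depend on the choice of a large $J$.
\end{proof}

\subsection{Convergence of the process}

Let $D=8/(\sqrt\pi\,\Omega)$. It depends neither on $G$ nor on the subsequence.
Proposition~\ref{law} reads
\[
 D\sin\psi\,U'(\psi)=\int_\psi^\pi(G-U)\sin\psi'\dd\psi',
\]
which is the integrated form of $U-\cL U=G$. Take $G=(1+\lambda_k)P_k$, with
$\lambda_k=Dk(k+1)$ and $k\geq1$. Then $V=U-P_k$ is bounded, has mean zero, and
satisfies $D\sin\psi\,V'=-\int_\psi^\pi V\sin\psi'\dd\psi'$. Integration by
parts gives $D\int V'^2\dd\mu=-\int V^2\dd\mu$. So $U=P_k$, and no subsequence
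is needed.

\emph{Finite-dimensional distributions.} By Lemma~\ref{strong} and
\eqref{drift},
$\E(u_1\mid\cF_0)=(1-\delta\lambda_k)u_0+o(\delta)$ in $L^1$. Iterating and
using stationarity, we get
\[
 \E\bigl(P_k(p_{\lfloor t/\delta\rfloor})\mid\cF_0\bigr)
 -e^{-\lambda_kt}P_k(p_0)\to0\quad\text{in }L^1 .
\]
Polynomials are dense in $C([-1,1])$, so the same holds for any continuous
function and the semigroup $e^{t\cL}$. By Lemma~\ref{strong}, $z_0$ is
asymptotically $\cF_0$-measurable. Successive conditioning now gives the
convergence of finite-dimensional distributions under $\mu$. It also gives it
under any continuous initial density, which we may symmetrize. A restart occurs
before time $t/\delta$ with probability $o(1)$, so these statements hold for
the billiard itself.

\emph{Tightness.} Take $k=1$. Subtracting the drift \eqref{drift} from
$u_{\lfloor t/\delta\rfloor}$ gives a martingale, bounded on bounded time
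intervals. Its finite-dimensional distributions converge to those of a
continuous martingale. For uniformly integrable martingales, this implies
convergence in the Skorokhod topology \cite[Proposition 1.2]{Ald89}. The drift
is $O(\delta)$ per step. Hence the processes $u_{\lfloor t/\delta\rfloor}$ are
tight, with continuous limits.

It remains to pass from $u$ to $p$. Given $\epsilon>0$, choose finitely many
typical heights $y_i$ with $\cM(y_i)\leq C\ell^2$, such that the corresponding
values of $p$ are $\epsilon$-dense in $[-1,1]$. Consider the times up to
$t/\delta$ at which the chain is in $\cR$, at a level $h$ in one of the bands
$[y_i,y_i+N]$. By Proposition~\ref{global}(a), the sum of $|u-\bar u(h)|^2$
over these times has expectation at most $CN\ell^2\,t/(\delta Z)=O(1/N)$. So
with probability tending to $1$, we have $u=p+o(1)$ at all these times. By
\eqref{skip} and Lemma~\ref{barrier}(b), with probability tending to $1$, the
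orbit cannot move from well below a band to well above it, or conversely,
without such a time. The oscillation of $p$ on any time interval is then at
most that of $u$ plus $C\epsilon$. This proves tightness under $\mu$, hence
under any continuous density.

Approximating the initial density in $L^1(\mu)$ by continuous ones completes
the proof of Theorem~\ref{main}. \qed

\end{document}
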